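\documentclass{amsart}

\usepackage{amssymb, enumerate}

\newenvironment{enumeratea}
{\begin{enumerate}[\upshape (a)]}
{\end{enumerate}}

\newtheorem*{maintheorem}{Main theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}

\numberwithin{equation}{section}

\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\bH{\mathbf{H}}
\newcommand\bT{\mathbf{T}}
\newcommand\rH{\mathrm{H}}
\newcommand\rR{\mathrm{R}}
\newcommand\GL{\mathrm{GL}}
\newcommand\Gal{\mathrm{Gal}}
\newcommand\gm{\mathbb{G}_{\mathrm{m}}}
\newcommand\piet{\pi_{1}^{\mathrm{\acute{e}t}}}

\begin{document}

\title{The virtual Betti numbers of an algebraic variety}
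\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Betti numbers of the finite \'etale covers of a normal complex variety are unbounded, unless its \'etale fundamental group is virtually nilpotent. No linearity assumption is made on the group, and the same holds for covers of prime power degree. We deduce a classification of the smooth projective varieties whose covers have bounded Betti numbers. The statements are topological, but the proofs use the action of an absolute Galois group on the fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed orientable irreducible $3$-manifold. The virtual infinite Betti number conjecture (see \cite{cochran-masters}), whose proof was completed by Agol \cite{agol}, asserts that one of the following holds.

\begin{enumeratea}
\item The fundamental group of $M$ is virtually solvable.
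\item The finite covers of $M$ have arbitrarily large Betti numbers.
\end{enumeratea}

It is essential to allow all finite covers. Calegari and Dunfield \cite{calegari-dunfield} constructed, conditionally, an infinite tower of hyperbolic rational homology spheres. Boston and Ellenberg \cite{boston-ellenberg} made the construction unconditional, and showed that the group of the tower, an open subgroup of $\mathrm{SL}_{2}(\ZZ_{3})$, is the whole pro-$3$ completion of the fundamental group of one of these manifolds.

In this paper we solve the virtual infinite Betti number problem for complex algebraic varieties, in every dimension. We also show that the phenomenon found by Boston and Ellenberg never occurs for a variety.

We do not know of a place where the problem is stated for varieties, but several theories answer it in special cases. If the Euler characteristic is not zero, the Betti numbers grow linearly with the degree of the cover. By L\"uck's theorem \cite{lueck}, the same is true in a tower with a nonzero $L^{2}$-Betti number; this applies to Gromov's K\"ahler hyperbolic manifolds \cite{gromov} when their fundamental group is residually finite. For $p$-adic analytic towers with vanishing $L^{2}$-Betti numbers there are upper bounds \cite{blls}. Abelian covers are governed by the cohomology jump loci, and are well understood \cite{simpson, schnell, liu-maxim-wang}. There are strong restrictions on solvable fundamental groups \cite{arapura-nori, delzant}, and linear representations can be studied by nonabelian Hodge theory (see for example \cite{deng-wang}). As far as we know, none of this excludes a smooth projective variety with infinite \'etale fundamental group, all of whose covers have the same rational cohomology and no $\rH^{1}$. The difficulty is that such a group need not have any infinite linear representation.

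Our approach is arithmetic. We may assume that the variety $X$ is defined over a number field, so that the Galois group acts on the characteristic finite quotients $G$ of the fundamental group. If the cover with group $G$ has the same cohomology as $X$, then over a finite field all its twists have as many points as $X$. In Section~\ref{sec:fixed} we deduce from this that the number of fixed points of a Galois element $\sigma$ on $G$ divides $\det(1 - \rho_{\ell}(\sigma))$ in $\ZZ_{\ell}$, where the $\rho_{\ell}$ are $\ell$-adic representations that depend only on $X$. Counting points on twisted covers is a familiar device in anabelian geometry, going back to Tamagawa \cite{tamagawa}.

In Section~\ref{sec:uniform} we find, for each $\ell$, a pro-$\ell$ element for which the valuation of this determinant is bounded independently of $\ell$. For Tate modules of abelian varieties this follows from the theorems on homotheties of Bogomolov, Serre and Wintenberger \cite{bogomolov, wintenberger}. Like them we reduce the question to class field theory, but we use an ultraproduct and Linnik's theorem in place of $\ell$-adic Hodge theory.

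These two results bound the ranks of the Galois-stable sections of $G$. In Section~\ref{sec:structure} we derive the structure of the fundamental group from this bound, and in Section~\ref{sec:projective} we combine it with the theory of jump loci.

For a complex variety $Y$, set $b(Y) = \sum_{i}\dim \rH^{i}_{c}(Y, \QQ)$. If $Y$ is smooth or proper, this is the sum of the usual Betti numbers. A \emph{cover} will always be connected, finite and \'etale.

\begin{maintheorem}[Theorems \ref{thm:nilpotent} and \ref{thm:projective}]
Let $X$ be a normal complex variety.

\begin{enumeratea}
\item If $b(Y)$ is bounded as $Y$ ranges over the covers of $X$, then $\piet(X)$ is virtually nilpotent.

\item More generally, let $\Sigma$ be a set of primes. If $b(Y)$ is bounded as $Y$ ranges over the Galois covers whose degree is a product of primes in $\Sigma$, then the maximal pro-$\Sigma$ quotient of $\piet(X)$ is virtually nilpotent.

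\item Suppose that $X$ is smooth and projective. The Betti numbers of the covers of $X$ are bounded if and only if some cover $X'$ has a morphism $a\colon X' \to A$ to an abelian variety that induces an isomorphism of \'etale fundamental groups, and for which all the sheaves $\rR^{i}a_{*}\QQ$ are constant.
\end{enumeratea}
\end{maintheorem}

Let us say what is not proved. We obtain no rate of growth, and we do not say in which degree the Betti numbers grow. The method does not apply to arbitrary K\"ahler manifolds. In positive characteristic it only handles one prime at a time (Proposition~\ref{prop:char-p}).

Section~\ref{sec:examples} shows by examples that the conclusions cannot be improved in the obvious ways, and gives a characterization of the \'etale quotients of abelian varieties.

\section{Conventions}\label{sec:conventions}

A variety is a geometrically integral separated scheme of finite type over a field. Number fields are subfields of $\overline{\QQ} \subseteq \CC$, and we write $\Gal_{K} = \Gal(\overline{\QQ}/K)$. If $Y$ is a variety over a number field, $b(Y)$ means $b(Y_{\CC})$. Frobenius elements are arithmetic.

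If $Y' \to Y$ is a cover, the pullback $\rH^{*}_{c}(Y, \QQ) \to \rH^{*}_{c}(Y', \QQ)$ is injective, because of the trace map. Hence $b(Y') \geq b(Y)$, with equality if and only if the pullback is an isomorphism.

Subgroups of profinite groups are closed, and generation is meant topologically. A \emph{pro-$\ell$ element} is one that generates a pro-$\ell$ group. If $\gamma$ acts on a group $G$, we denote by $G^{\gamma}$ the subgroup of fixed points. The lower central series of a group $\Delta$ is $\Delta = C^{1}\Delta \supseteq C^{2}\Delta \supseteq \cdots$. The $\ell$-adic valuation is $v_{\ell}$.

\section{Fixed points in a tower with constant cohomology}\label{sec:fixed}

Let $X$ be a normal variety of dimension $n \geq 1$ over a number field $K$, with a point $x \in X(K)$. Set $\pi = \piet(X_{\overline{\QQ}}, x)$. This is the profinite completion of $\pi_{1}(X(\CC), x)$, so it is finitely generated. The point $x$ splits the arithmetic fundamental group as $\Pi = \pi \rtimes \Gal_{K}$.

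\begin{definition}
An \emph{arithmetic quotient} of $\pi$ is a quotient $\Gamma$ whose kernel is normal in $\Pi$. Then $\Pi$ acts on $\Gamma$ by conjugation, and a subgroup of $\Gamma$ is \emph{stable} if it is invariant under $\Pi$.

For an open subgroup $U \subseteq \Gamma$, let $X_{U}$ be the corresponding cover of $X_{\overline{\QQ}}$. We say that $\Gamma$ is \emph{bounded} if $b(X_{U})$ is bounded, and \emph{constant} if $b(X_{U}) = b(X)$ for all $U$.
\end{definition}

Since $\Gamma$ is finitely generated, its open characteristic subgroups are cofinal; hence so are its open stable subgroups. If $U$ is open and stable, with inverse image $\widetilde{U}$ in $\pi$, then the subgroup $\widetilde{U} \rtimes \Gal_{K}$ of $\Pi$ defines a model of $X_{U}$ over $K$ with a rational point. So $U$ is an arithmetic quotient of the fundamental group of $X_{U}$.

\begin{lemma}\label{lem:constant}
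If $\Gamma$ is bounded, then every sufficiently small open stable subgroup $U$ is constant, as a quotient of the fundamental group of $X_{U}$. If $\Gamma$ is constant, this holds for every open stable $U$.
\end{lemma}

\begin{proof}
The number $b(X_{U})$ does not decrease when $U$ shrinks. So it is enough that $U$ be contained in a subgroup for which this number is maximal.
\end{proof}

We now attach a system of Galois representations to $X$. By resolution of singularities, in the Grothendieck group of $K$-schemes of finite type we can write
\begin{equation}\label{eq:class}
   [X] = [Z_{0}] + \sum_{j \geq 1} \pm [Z_{j}]\,,
\end{equation}
where the $Z_{j}$ are smooth and projective, $Z_{0}$ is birational to $X$, and $\dim Z_{j} < n$ for $j \geq 1$. Let $Z$ be the disjoint union of the $Z_{j}$, considered as a scheme over $\QQ$. For each prime $\ell$, let
   \[
   \rho_{\ell}\colon \Gal_{\QQ} \longrightarrow \GL_{N}(\ZZ_{\ell})
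   \]
be the representation on
   \[
   \bigoplus_{i < 2n} \rH^{i}\bigl(Z \times_{\QQ} \overline{\QQ}, \ZZ_{\ell}(n)\bigr)/\text{torsion}\,.
   \]
The rank $N$ does not depend on $\ell$. We also write $\rho_{\ell}$ for the composite with $\Pi \to \Gal_{K} \subseteq \Gal_{\QQ}$.

Let $S$ be a finite set of primes outside of which $Z$ has good reduction. Deligne's theorem \cite{weil1} gives the following.

\begin{lemma}\label{lem:weights}
Let $q \notin S \cup \{\ell\}$ be a prime. Then $\rho_{\ell}$ is unramified at $q$. If $\phi$ is a Frobenius element at $q$, the characteristic polynomial of $\rho_{\ell}(\phi^{-1})$ has rational coefficients, and for each complex root $\beta$ we have that $|\beta| < 1$ and that $q^{n}\beta$ is an algebraic integer. In particular, no eigenvalue of $\rho_{\ell}(\phi)$ is a root of unity. \qed
\end{lemma}

Everything that follows rests on the next result.

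\begin{proposition}\label{prop:fixed}
Let $G$ be a finite arithmetic quotient of $\pi$, and assume that it is constant. Then for every prime $\ell$ and every $\gamma \in \Pi$, the order of $G^{\gamma}$ divides $\det\bigl(1 - \rho_{\ell}(\gamma)\bigr)$ in $\ZZ_{\ell}$.
\end{proposition}

\begin{proof}
The subgroup $G^{\gamma}$ is a locally constant function of $\gamma$, and the determinant is continuous, so the set of $\gamma$ for which the statement holds is closed. By Chebotarev's theorem we may assume that $\gamma = g\phi$, where $g \in \pi$ and $\phi \in \Gal_{K}$ is a Frobenius element at a place $v$ outside any given finite set.

Let $Y \to X$ be the cover with group $G$, with its model over $K$. It is a torsor under the finite \'etale $K$-group scheme defined by the action of $\Gal_{K}$ on $G$. Excluding finitely many places, we may assume that $v \nmid \ell$, that $v$ does not lie over $S$, and that this torsor and the relation~\eqref{eq:class} reduce modulo $v$. Call $\FF_{q}$ the residue field, and $Y_{v} \to X_{v}$ the reduced torsor. By hypothesis $b(Y) = b(X)$. So, by constructibility and base change for cohomology with compact supports, we may also assume that
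\begin{equation}\label{eq:same}
   \rH^{*}_{c}(X_{v, \overline{\FF}_{q}}, \QQ_{\ell}) \longrightarrow
   \rH^{*}_{c}(Y_{v, \overline{\FF}_{q}}, \QQ_{\ell})
\end{equation}
is an isomorphism.

The group $G \rtimes \langle\phi\rangle$ acts on $Y_{v}(\overline{\FF}_{q})$, and $G$ acts freely. For $r \geq 1$, the fixed points of $\gamma^{r}$ are the $\FF_{q^{r}}$-points of a twist $Y' \to X_{v, \FF_{q^{r}}}$ of the torsor. By~\eqref{eq:same} this morphism induces an isomorphism in cohomology, compatible with Frobenius. By the Grothendieck--Lefschetz trace formula, $\gamma^{r}$ has exactly $\#X_{v}(\FF_{q^{r}})$ fixed points. The group $G^{\gamma}$ commutes with $\gamma^{r}$, so it acts freely on them. Hence $|G^{\gamma}|$ divides, in $\ZZ_{\ell}$, each of the numbers
   \[
   u_{r} = q^{-rn}\,\#X_{v}(\FF_{q^{r}}) \qquad (r \geq 1)\,.
   \]

On the other hand, \eqref{eq:class} and the trace formula for the $Z_{j}$ give
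   \[
   u_{r} = 1 + \sum_{i}\epsilon_{i}\beta_{i}^{r}\,,
   \]
where $\epsilon_{i} = \pm 1$ and each $\beta_{i}$ is an eigenvalue of $\rho_{\ell}(\phi^{-1})$. The term $1$ comes from $\rH^{2n}$ of $Z_{0}$. Write $P(T) = \det\bigl(T - \rho_{\ell}(\phi^{-1})\bigr) = \sum_{j}a_{j}T^{j}$, with $a_{j} \in \ZZ_{\ell}$. Then
   \[
   \sum_{j}a_{j}u_{j+1} = P(1) + \sum_{i}\epsilon_{i}\beta_{i}P(\beta_{i}) = P(1)\,.
   \]
So $|G^{\gamma}|$ divides $P(1)$, which differs from $\det(1 - \rho_{\ell}(\gamma))$ by a unit.
\end{proof}

\section{A uniform bound for Galois representations}\label{sec:uniform}

We keep the notation of Section~\ref{sec:fixed}.

\begin{proposition}\label{prop:uniform}
There exist an integer $c$ and, for each prime $\ell$, a pro-$\ell$ element $\sigma_{\ell} \in \Gal_{K}$, such that
   \[
   v_{\ell}\bigl(\det(1 - \rho_{\ell}(\sigma_{\ell})^{\ell^{k}})\bigr) \leq c + Nk
   \]
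for all $\ell$ and all $k \geq 0$.
\end{proposition}

The point is that $c$ does not depend on $\ell$. Using only the powers of one Frobenius element would lead to a problem of Wieferich type, so we need the whole Galois group.

Let $H_{\ell} \subseteq \GL_{N}(\ZZ_{\ell})$ be the image of $\Gal_{\QQ}$, and let $H'_{\ell}$ be the normal subgroup of matrices congruent to $1$ modulo $2\ell$. Set
   \[
   c_{\ell} = \min_{h \in H'_{\ell}} v_{\ell}\bigl(\det(1 - h)\bigr)\,.
   \]
Some power of a Frobenius element lies in $\Gal_{K}$ and maps into $H'_{\ell}$, so $c_{\ell}$ is finite by Lemma~\ref{lem:weights}. If $h \in H'_{\ell}$, then $1 + h + \dots + h^{\ell-1}$ is $\ell$ times an invertible matrix, and therefore
   \[
   v_{\ell}\bigl(\det(1 - h^{\ell^{k}})\bigr) = v_{\ell}\bigl(\det(1 - h)\bigr) + Nk\,.
   \]
Since $H'_{\ell}$ is a pro-$\ell$ group, an element that maps to $h$ can be replaced by its pro-$\ell$ part. This proves the Proposition for any finite set of primes. Furthermore, for $\ell > [K:\QQ]$ every pro-$\ell$ element of $\Gal_{\QQ}$ lies in $\Gal_{K}$. So it is enough to show that the $c_{\ell}$ are bounded.

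Suppose that they are not. Choose an infinite set of primes along which $c_{\ell}$ tends to infinity, and a nonprincipal ultrafilter on it. Until the end of the section, products are taken over this set, and limits and the words ``almost all'' refer to the ultrafilter.

Let $O$ be the quotient of $\prod_{\ell}\ZZ_{\ell}$ by the ideal of sequences $(a_{\ell})$ with $\lim v_{\ell}(a_{\ell}) = \infty$. The function $\lim v_{\ell}(a_{\ell})$ makes $O$ into a discrete valuation ring, with uniformizer $t = (\ell)_{\ell}$, and $O/t^{m}$ is the ultraproduct of the rings $\ZZ/\ell^{m}$. The fraction field $F$ of $O$ has characteristic~$0$.

Let $H$ and $H'$ be the images of $\prod H_{\ell}$ and $\prod H'_{\ell}$ in $\GL_{N}(O)$, and let $\bH$ and $\bH'$ be their Zariski closures in $\GL_{N,F}$. Then $\bH'$ is normal in $\bH$. Our assumption says that
\begin{equation}\label{eq:vanishing}
   \det(1 - h) = 0 \quad\text{on } \bH'.
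\end{equation}

\begin{lemma}\label{lem:descend}
Let $f\colon \bH \to \GL_{M,F}$ be a homomorphism that is trivial on $\bH'$. After a change of basis, $f(H) \subseteq \GL_{M}(O)$. For each $m \geq 1$, the reduction of $f$ modulo $t^{m}$ is induced on $H$ by homomorphisms
   \[
   f_{\ell,m}\colon H_{\ell}/H'_{\ell} \longrightarrow \GL_{M}(\ZZ/\ell^{m})\,,
   \]
defined for almost all $\ell$, whose images have order prime to $\ell$.
\end{lemma}

\begin{proof}
The entries of $f(h)$ are polynomials over $F$ in the entries of $h$ and in $1/\det h$. So $f(H)$ has bounded denominators, and preserves a lattice; we take a basis of this lattice. By choosing representatives for the coefficients of the polynomials, we get maps $f_{\ell}$ from $H_{\ell}$ to the $M \times M$ matrices over $\QQ_{\ell}$. Fix $m$. For almost all $\ell$, the map $f_{\ell}$ has integral values, is multiplicative modulo $\ell^{m}$, and is congruent to $1$ modulo $\ell^{m}$ on $H'_{\ell}$. Indeed, if one of these statements failed for almost all $\ell$, a choice of counterexamples would give elements of $H$ or $H'$ contradicting the same statement for $f$. We define $f_{\ell,m}$ to be the reduction of $f_{\ell}$.

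Assume that $\ell > \max(N, 2M)$ and that $f_{\ell,m+1}$ is defined. Take $h \in H_{\ell}$ whose image in $H_{\ell}/H'_{\ell} \subseteq \GL_{N}(\FF_{\ell})$ has order a power of $\ell$; this order divides $\ell$. Write $f_{\ell}(h) = 1 + y$, so that $(1+y)^{\ell} \equiv 1$ modulo $\ell^{m+1}$. Then $y$ is nilpotent modulo $\ell$, so $y^{M} \equiv 0$ modulo $\ell$, and $y^{\ell-1} \equiv 0$ modulo $\ell^{2}$. By the binomial formula, $(1+y)^{\ell} - 1$ is $\ell y$ times an invertible matrix. Hence $y \equiv 0$ modulo $\ell^{m}$. Thus $f_{\ell,m}$ kills the Sylow $\ell$-subgroups.
\end{proof}

\begin{lemma}\label{lem:character}
There exist an integer $D \geq 1$ and a character $\Psi\colon \bH \to \gm$, defined over $F$ and trivial on $\bH'$, such that $\det\bigl(\Psi(h) - h^{\otimes D}\bigr) = 0$ on $\bH$.
\end{lemma}

The identity in the statement means that $\Psi(h)$ is always a product of $D$ eigenvalues of $h$. We first show how it leads to a contradiction.

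\begin{proof}[Proof of Proposition~\ref{prop:uniform}]
Fix $m \geq 1$. By Lemmas \ref{lem:descend} and~\ref{lem:character}, for almost all $\ell$ we have a character $\Psi_{\ell}\colon \Gal_{\QQ} \to (\ZZ/\ell^{m})^{\times}$ that factors through $\rho_{\ell}$, has order dividing $\ell - 1$, and satisfies
\begin{equation}\label{eq:congruence}
   \det\bigl(\Psi_{\ell}(\sigma) - \rho_{\ell}(\sigma)^{\otimes D}\bigr) \equiv 0 \pmod{\ell^{m}}
\end{equation}
for all $\sigma \in \Gal_{\QQ}$. It is unramified outside $S \cup \{\ell\}$. By the Kronecker--Weber theorem it is a Dirichlet character, and because of its order its conductor divides
   \[
   d_{\ell} = 4\ell(\ell - 1)\prod_{p \in S}p\,.
   \]

Linnik's theorem says that the least prime congruent to $1$ modulo $d$ is bounded by a fixed power of $d$, for all $d \geq 2$ \cite[Chapter~18]{iwaniec-kowalski}. So there is a prime $q \equiv 1$ modulo $d_{\ell}$ with $q \leq \ell^{C}$, where $C$ depends only on $S$. Note that $q \notin S \cup \{\ell\}$. If $\phi$ is a Frobenius element at $q$, then $\Psi_{\ell}(\phi) = 1$, and by~\eqref{eq:congruence} the number
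   \[
   \delta = \det\bigl(1 - \rho_{\ell}(\phi^{-1})^{\otimes D}\bigr)
   \]
is divisible by $\ell^{m}$. By Lemma~\ref{lem:weights}, $\delta$ is a nonzero rational number of absolute value at most $2^{N^{D}}$, and $q^{nDN^{D}}\delta$ is an integer. Hence
   \[
   \ell^{m} \leq (2q^{nD})^{N^{D}} \leq \ell^{(1 + CnD)N^{D}}.
   \]
Since $m$ is arbitrary and $D$ does not depend on it, this is absurd.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:character}]
Let $\bH^{0}$ be the identity component of $\bH$. We claim that $\bH^{0}/(\bH^{0} \cap \bH')$ is commutative.

Choose $f\colon \bH \to \GL_{M,F}$ with kernel $\bH'$, and apply Lemma~\ref{lem:descend}. The image of $f_{\ell,m}$ has order prime to $\ell$, so it injects into $\GL_{M}(\FF_{\ell})$, and it has a faithful representation of degree $M$ in characteristic~$0$. By Jordan's theorem it has an abelian normal subgroup of index dividing some integer $J$ that depends only on $M$. So for $h_{1}, h_{2} \in H$ the matrices $f(h_{1})^{J}$ and $f(h_{2})^{J}$ commute modulo $t^{m}$ for all $m$, that is, they commute. By density the same holds for all $h_{1}, h_{2}$ in $\bH$. The $J$-th power map of $\bH^{0}$ is dominant, and the claim follows.

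Now we work over an algebraic closure $\overline{F}$. Let $\bT$ be a maximal torus of $\bH^{0}$. On $\bT$ we have $\det(1 - h) = \prod_{\mu}(1 - \mu(h))$, where $\mu$ ranges over the weights of $\bT$ on $\overline{F}{}^{N}$. By~\eqref{eq:vanishing}, some weight $\mu$ is trivial on the identity component of $\bT \cap \bH'$. So $\mu^{e}$ is trivial on $\bT \cap \bH'$ for some $e \geq 1$. The commutative group $\bH^{0}/(\bH^{0} \cap \bH')$ is the product of the torus $\bT/(\bT \cap \bH')$ and a unipotent group. Hence $\mu^{e}$ extends to a character $\psi$ of $\bH^{0}$ that is trivial on $\bH^{0} \cap \bH'$. The semisimple part of any $h \in \bH^{0}(\overline{F})$ is conjugate in $\bH^{0}$ to an element of $\bT$, so $\psi(h)$ is the $e$-th power of an eigenvalue of $h$.

Let $\Psi_{1}$ be the transfer of $\psi$ to $\bH$. It is a character, and its value at $h$ has the form $\prod_{j}\psi(x_{j}^{-1}h^{n_{j}}x_{j})$, where the $n_{j}$ are the lengths of the orbits of $h$ on $\bH/\bH^{0}$ and the $x_{j}$ represent these orbits. So $\Psi_{1}(h)$ is a product of $e\,[\bH : \bH^{0}]$ eigenvalues of $h$. Also, $\Psi_{1}$ is trivial on the normal subgroup $\bH^{0} \cap \bH'$, so a positive power of it is trivial on $\bH'$. The product of the conjugates of this power under $\Gal(\overline{F}/F)$ is the required character.
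\end{proof}

\section{The structure of the fundamental group}\label{sec:structure}

We start from the arithmetic form of the result.

\begin{theorem}\label{thm:arithmetic}
Let $X$ be as in Section~\ref{sec:fixed}, and let $\Gamma$ be a bounded arithmetic quotient of $\pi$. Then $\Gamma$ has an open stable subgroup of the form $\prod_{\ell}\Gamma_{\ell}$, where each $\Gamma_{\ell}$ is a virtually nilpotent $\ell$-adic analytic pro-$\ell$ group.
\end{theorem}

By Lemma~\ref{lem:constant} we may assume that $\Gamma$ is constant. Then Proposition~\ref{prop:fixed} applies to $G = \Gamma/U$ for every open stable $U$. We call these groups the \emph{finite levels} of $\Gamma$. Let $\sigma_{\ell} \in \Gal_{K} \subseteq \Pi$ be as in Proposition~\ref{prop:uniform}.

\begin{lemma}\label{lem:rank}
Suppose that $\Gamma$ is constant. There is an integer $R$ with the following property. Let $\ell$ be a prime, $G$ a finite level of $\Gamma$, and $B \trianglelefteq A \subseteq G$ subgroups invariant under $\sigma_{\ell}$, with $A/B \simeq \FF_{\ell}^{r}$. Then $r \leq R$.
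\end{lemma}

\begin{proof}
We may assume that $r \geq 1$. The element $\sigma_{\ell}$ acts on $G$ with order a power of $\ell$, and the number of Sylow $\ell$-subgroups of $A$ is prime to $\ell$, so one of them is invariant. It surjects onto $A/B$; hence we may assume that $A$ is an $\ell$-group.

The action of $\sigma_{\ell}$ on $A/B$ is unipotent. So $\gamma = \sigma_{\ell}^{\ell^{k}}$ acts trivially on $A/B$ for $k = \lceil \log_{2} r\rceil$. The map $a \mapsto a^{-1}\gamma(a)$ sends $A$ into $B$, and its nonempty fibers are cosets of $A^{\gamma}$; therefore $|A^{\gamma}| \geq |A/B| = \ell^{r}$. Since $A^{\gamma}$ is an $\ell$-subgroup of $G^{\gamma}$, Propositions \ref{prop:fixed} and~\ref{prop:uniform} give
   \[
   r \leq c + N\lceil \log_{2} r\rceil\,,
   \]
and this bounds $r$.
\end{proof}

The next three lemmas follow the usual analysis of profinite groups of finite rank, due to Lubotzky and Mann \cite{lubotzky-mann}. The Galois action is what takes us from solvable to nilpotent groups; it plays a similar role in \cite{arapura-nori}.

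\begin{lemma}\label{lem:prosolvable}
If $\Gamma$ is constant, it has an open stable prosolvable subgroup.
\end{lemma}

\begin{proof}
Each finite level has a Sylow $2$-subgroup invariant under $\sigma_{2}$; by compactness, $\Gamma$ has one too. Call it $P$. Lemma~\ref{lem:rank}, applied to the Frattini quotients of the images of $P$ in the finite levels, shows that $P$ is generated by $R$ elements. So the Frattini subgroup $\Phi(P)$ is open in $P$, and there is an open stable subgroup $U \subseteq \Gamma$ with $U \cap P \subseteq \Phi(P)$.

A theorem of Tate says that a normal subgroup of a finite group that meets a Sylow $2$-subgroup inside the Frattini subgroup of the latter has a normal $2$-complement (\cite{tate}, \cite[IV.4.7]{huppert}). This applies to $U/U' \subseteq \Gamma/U'$ for every open stable $U' \subseteq U$. Groups of odd order are solvable \cite{feit-thompson}, so $U$ is prosolvable.
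\end{proof}

\begin{lemma}\label{lem:pronilpotent}
If $\Gamma$ is constant and prosolvable, it has an open stable pronilpotent subgroup.
\end{lemma}

\begin{proof}
In each finite level, choose a maximal chain of stable subgroups. Each factor $V$ of such a chain is a simple $\FF_{\ell}[\Pi]$-module for some prime $\ell$. It has dimension at most $R$ by Lemma~\ref{lem:rank}, and is semisimple under $\Gamma$ by Clifford's theorem.

By a theorem of Mal'cev, a solvable group of matrices of size at most $R$ over an algebraically closed field has a triangularizable normal subgroup of index at most $R'$, where $R'$ depends only on $R$ \cite[Theorem~3.6]{wehrfritz}. If the group acts semisimply, this subgroup is diagonalizable. Let $\Gamma_{1}$ be the intersection of the open subgroups of $\Gamma$ of index at most $R'$; it is open and stable. For each $V$, the representation of $\Gamma_{1}$ on $V \otimes \overline{\FF}_{\ell}$ is a sum of at most $R$ characters.

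These characters are permuted by $\Gal_{K}$, so each of them is fixed by $\tau^{R!}$ for all $\tau \in \Gal_{K}$. Hence they are trivial on the subgroup $\Gamma_{2} \subseteq \Gamma_{1}$ generated by the commutators and by the elements $g^{-1}\tau^{R!}(g)$, with $g \in \Gamma_{1}$ and $\tau \in \Gal_{K}$. This subgroup does not depend on $V$, and it is open, by Lemma~\ref{lem:coinvariants} below applied to $X_{\Gamma_{1}}$. An open stable subgroup of $\Gamma$ contained in $\Gamma_{2}$ centralizes all the factors $V$, so its image in each finite level is nilpotent.
\end{proof}

\begin{lemma}\label{lem:pro-l}
If $\Gamma$ is constant and is a pro-$\ell$ group, it is $\ell$-adic analytic and virtually nilpotent.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:rank}, every open characteristic subgroup of $\Gamma$ is generated by $R$ elements. A pro-$\ell$ group with a cofinal system of open normal subgroups generated by $R$ elements has finite rank; so it is analytic, and has an open characteristic uniform subgroup $W$ \cite[Chapters 3, 4 and~8]{ddms}. Let $\mathfrak{w}$ be the Lie algebra of $W$ over $\QQ_{\ell}$.

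Let $\phi \in \Gal_{K}$ be a Frobenius element at a place not lying over $S \cup \{\ell\}$. For $r \geq 1$ we have $\det(1 - \rho_{\ell}(\phi^{r})) \neq 0$. By Proposition~\ref{prop:fixed}, the images of $W^{\phi^{r}}$ in the finite levels have bounded order. So $W^{\phi^{r}}$ is finite, hence trivial, and $\phi^{r}$ fixes no nonzero vector of $\mathfrak{w}$. By Jacobson's theorem \cite{jacobson}, a finite-dimensional Lie algebra with an automorphism that has no root of unity among its eigenvalues is nilpotent. So $\mathfrak{w}$ is nilpotent, and so is $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arithmetic}]
We apply Lemmas \ref{lem:constant}, \ref{lem:prosolvable} and~\ref{lem:pronilpotent} in turn, each time replacing $X$ with the corresponding cover. This shows that $\Gamma$ has an open pronilpotent subgroup. Hence a sufficiently small open stable subgroup $U$ is pronilpotent and constant. It is the product of its Sylow subgroups, each of which is a constant arithmetic quotient of the fundamental group of $X_{U}$. We conclude by Lemma~\ref{lem:pro-l}.
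\end{proof}

\begin{theorem}\label{thm:nilpotent}
Let $X$ be a normal complex variety, and $\Sigma$ a set of primes. Suppose that $b(Y)$ is bounded as $Y$ ranges over the Galois covers of $X$ whose degree is a product of primes in $\Sigma$. Then the maximal pro-$\Sigma$ quotient of $\piet(X)$ is virtually nilpotent.
\end{theorem}

\begin{proof}
We may assume that $\Sigma \neq \emptyset$ and $\dim X \geq 1$. The hypothesis and the conclusion depend only on the topological space $X(\CC)$. We can write $X$ as a fiber of a family of normal varieties over a variety defined over $\overline{\QQ}$, at a complex point lying over the generic point. After shrinking the base, the family is topologically locally trivial \cite[Corollaire~5.1]{verdier}. So we may assume that $X$ is defined over a number field $K$, and that it has a rational point.

The maximal pro-$\Sigma$ quotient $\Gamma$ of $\pi$ is arithmetic and bounded. Let $U = \prod_{\ell \in \Sigma}\Gamma_{\ell}$ be as in Theorem~\ref{thm:arithmetic}, and set $\Delta = \pi_{1}(X_{U}(\CC))$. This group is finitely generated, and $U$ is its pro-$\Sigma$ completion, so $\Gamma_{\ell}$ is its pro-$\ell$ completion.

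Fix $\ell_{0} \in \Sigma$. The Hirsch length of the nilpotent group $\Delta/C^{s}\Delta$ is the dimension of its pro-$\ell_{0}$ completion, so it is at most $\dim \Gamma_{\ell_{0}}$ for all $s$. Hence $C^{s}\Delta/C^{s+1}\Delta$ is finite for some $s$. If $\ell$ does not divide its order, then every quotient $Q$ of $\Delta$ that is a finite $\ell$-group satisfies $C^{s}Q = C^{s+1}Q$, and therefore $C^{s}Q = 1$. So all but finitely many of the $\Gamma_{\ell}$ are nilpotent of class less than $s$. The others are virtually nilpotent, and the result follows.
\end{proof}

\subsection*{A finiteness lemma}
It remains to prove the following variant of a theorem of Katz and Lang \cite{katz-lang}, which was needed in Lemma~\ref{lem:pronilpotent}.

\begin{lemma}\label{lem:coinvariants}
Let $X$ be as in Section~\ref{sec:fixed}, and let $r \geq 1$. The quotient of $\pi^{\mathrm{ab}}$ by the subgroup generated by the images of $\tau^{r} - 1$, for $\tau \in \Gal_{K}$, is finite.
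\end{lemma}

\begin{proof}
Since $X$ is normal, the geometric fundamental group of a smooth affine open subset surjects onto $\pi$. By the Lefschetz theorem, so does that of a general linear curve section of this subset, which we can choose to be defined over $K$. So $\pi^{\mathrm{ab}}$ is a quotient of the Tate module $\prod_{\ell}T_{\ell}B$ of the generalized Jacobian $B$ of the curve, which is a semiabelian variety over $K$.

Let $\phi$ be a Frobenius element at a place of good reduction, with residue field $\FF_{q}$ of characteristic $p$. The cokernel of $\phi^{r} - 1$ on $\prod_{\ell \neq p}T_{\ell}B$ is the prime-to-$p$ part of the group of $\FF_{q^{r}}$-points of the reduction of $B$, so it is finite. A second place, of residue characteristic different from $p$, takes care of $T_{p}B$.
\end{proof}

\section{The projective case}\label{sec:projective}

\begin{theorem}\label{thm:projective}
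Let $X$ be a smooth projective complex variety. The following conditions are equivalent.

\begin{enumeratea}
\item The Betti numbers of the covers of $X$ are bounded.

\item There exist a cover $X'$ of $X$ and a morphism $a\colon X' \to A$ to an abelian variety, such that $\piet(X') \to \piet(A)$ is an isomorphism and all the sheaves $\rR^{i}a_{*}\QQ$ are constant.
\end{enumeratea}

In particular, they imply that $\piet(X)$ is virtually abelian.
\end{theorem}

Besides Theorem~\ref{thm:nilpotent}, we need a statement about abelian covers. It is essentially known (compare \cite{liu-maxim-wang}).

\begin{lemma}\label{lem:albanese}
Let $X$ be a smooth projective complex variety whose abelian covers have bounded Betti numbers, and let $a\colon X \to A$ be its Albanese morphism. Then $\rR a_{*}\CC$ is a direct sum of shifts of local systems of rank one and finite order. In particular, $a$ is surjective.
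\end{lemma}

\begin{proof}
For a character $\chi$ of $\pi_{1}(A)$, let $\CC_{\chi}$ be the corresponding local system. Let $\mathcal{V}$ be the set of $\chi$ such that $\rH^{*}(X, a^{*}\CC_{\chi}) \neq 0$. A finite group of characters defines an abelian cover of $X$, whose cohomology is the sum of the corresponding $\rH^{*}(X, a^{*}\CC_{\chi})$. So $\mathcal{V}$ contains only finitely many characters of finite order. By Simpson's theorem \cite{simpson}, $\mathcal{V}$ is a finite union of translates of subtori by characters of finite order. Hence $\mathcal{V}$ is finite, and consists of characters of finite order.

By the decomposition theorem \cite{bbd}, $\rR a_{*}\CC$ is a sum of shifts of simple perverse sheaves. Let $P$ be one of them. The structure theorem for simple perverse sheaves on abelian varieties \cite{schnell} gives a surjective homomorphism with connected fibers $f\colon A \to B$, a perverse sheaf $Q$ on $B$ with positive Euler characteristic, and a character $\chi$, such that $P \otimes \CC_{\chi}$ is a shift of $f^{*}Q$. For each character $\eta$ of $\pi_{1}(B)$, the sheaf $Q \otimes \CC_{\eta}$ has the same Euler characteristic as $Q$, so its cohomology is not zero. This cohomology is a summand of that of $f^{*}(Q \otimes \CC_{\eta})$, because $\CC$ is a summand of $\rR f_{*}\CC$. So $\chi \cdot f^{*}\eta \in \mathcal{V}$ for all $\eta$. It follows that $B$ is a point and that $\chi$ has finite order.
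\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:projective}]
Assume (b). Every cover of $X$ is dominated by a cover of $X'$, which has the form $X' \times_{A} A'$ for an isogeny $A' \to A$. By the Leray spectral sequence,
   \[
   b(X' \times_{A} A') \leq 2^{2\dim A}\sum_{i}\operatorname{rank} \rR^{i}a_{*}\QQ\,,
   \]
and this gives (a).

Assume (a); this condition passes to all covers of $X$. By Theorem~\ref{thm:nilpotent} we may assume that $\piet(X)$ is nilpotent. Set $\Delta = \pi_{1}(X(\CC))$; then $\piet(X)$ is the completion of $\Delta/C^{s}\Delta$ for some $s$. The Albanese morphism is surjective by Lemma~\ref{lem:albanese}, so it is injective on rational cohomology. Hence the cup product $\bigwedge^{2}\rH^{1}(X, \QQ) \to \rH^{2}(X, \QQ)$ is injective. Its kernel is dual to $(C^{2}\Delta/C^{3}\Delta) \otimes \QQ$ \cite{sullivan}, so $C^{2}\Delta/C^{3}\Delta$ is finite. Then the finitely generated nilpotent group $\Delta/C^{s}\Delta$ has finite commutator subgroup, and is virtually abelian.

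Passing to a further cover, we may assume that $\piet(X)$ is abelian and torsion-free. Then the Albanese morphism $a\colon X \to A$ induces an isomorphism of \'etale fundamental groups. Choose an isogeny $A' \to A$ that trivializes the local systems given by Lemma~\ref{lem:albanese}. The projection $X \times_{A} A' \to A'$ satisfies (b).
\end{proof}

\section{Examples and applications}\label{sec:examples}

First of all, a variety cannot behave like the $3$-manifold of Boston and Ellenberg.

\begin{corollary}
Let $X$ be a normal complex variety and $\Sigma$ a set of primes. Suppose that $X$ has infinitely many Galois covers $Y$ whose degree is a product of primes in $\Sigma$, and that $\rH^{1}(Y, \QQ) = 0$ for all of them. Then the numbers $b(Y)$ are unbounded.
\end{corollary}

\begin{proof}
Otherwise, by Theorem~\ref{thm:nilpotent}, the pro-$\Sigma$ completion of $\pi_{1}(Y(\CC))$ is infinite and nilpotent for one of these covers. Its abelianization is then infinite, so $\rH^{1}(Y, \QQ) \neq 0$.
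\end{proof}

Following Koll\'ar \cite{kollar}, we say that $\piet(X)$ is \emph{generically large} if, for every subvariety of positive dimension through a very general point, the fundamental group of its normalization has infinite image in $\piet(X)$.

\begin{corollary}
Let $X$ be a smooth projective complex variety. Assume either that $\piet(X)$ is generically large, or that $X(\CC)$ is aspherical with residually finite fundamental group. Then the covers of $X$ have bounded Betti numbers if and only if one of them is an abelian variety.
\end{corollary}

\begin{proof}
The condition is clearly sufficient. Conversely, let $a\colon X' \to A$ be as in Theorem~\ref{thm:projective}. Since $\rR^{0}a_{*}\QQ$ is constant and $X'$ is connected, the fibers of $a$ are nonempty and connected.

We claim that $a$ is generically finite. In the first case, this holds because the fundamental groups of the fibers map trivially to $\piet(X') = \piet(A)$. In the second case $\pi_{1}(X'(\CC))$ embeds in $\piet(A)$, so it is abelian; then $a$ induces an isomorphism of topological fundamental groups, and is a homotopy equivalence, so $\dim X' = \dim A$.

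It follows that the constant sheaf $\rR^{2}a_{*}\QQ$ is zero, so no fiber has positive dimension. Then $a$ is bijective, hence an isomorphism.
\end{proof}

\begin{examples}\hfil
\begin{enumeratea}
\item In Theorem~\ref{thm:nilpotent} one cannot replace ``nilpotent'' with ``abelian''. Let $X$ be the complement of the zero section in an ample line bundle on an elliptic curve. It has the homotopy type of a Heisenberg nilmanifold, as do all its covers, so $b(Y) = 6$ for every cover $Y$.

\item The theorem is false for compact manifolds, even when $\Sigma$ contains all primes. The mapping torus of a hyperbolic automorphism of the real $2$-torus has covers with bounded Betti numbers, and its fundamental group is residually finite and not virtually nilpotent.

\item The first Betti number does not suffice, in contrast with the case of $3$-manifolds. Let $X$ be a smooth compact quotient of an irreducible bounded symmetric domain of rank at least~$2$. Its fundamental group is infinite and residually finite, and has Kazhdan's property (T), so $\rH^{1}(Y, \QQ) = 0$ for all covers $Y$.

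\item The condition on the sheaves $\rR^{i}a_{*}\QQ$ in Theorem~\ref{thm:projective} cannot be omitted. The blowup of an abelian surface at a point has abelian fundamental group, and its covers of degree $d$ have second Betti number $6 + d$.
\end{enumeratea}
\end{examples}

Finally, Section~\ref{sec:uniform} is not needed when only one prime is involved, and this gives a result in positive characteristic. Here $b(Y)$ is defined by $\ell$-adic cohomology with compact supports.

\begin{proposition}\label{prop:char-p}
Let $X$ be a normal variety over $\overline{\FF}_{p}$, and let $\ell \neq p$ be a prime. If $b(Y)$ is bounded as $Y$ ranges over the Galois covers of degree a power of $\ell$, then the maximal pro-$\ell$ quotient of $\piet(X)$ is virtually nilpotent.
\end{proposition}

\begin{proof}
This quotient $\Gamma$ is finitely generated, because $\rH^{1}(X, \FF_{\ell})$ is finite. We may assume that $n = \dim X \geq 1$, that $X$ has a model with a rational point over a finite field $K$, and, as in Lemma~\ref{lem:constant}, that $\Gamma$ is constant. Let $\phi$ be the Frobenius of $K$, and let $\rho_{\ell}$ be the representation of the Galois group of $K$ on $\bigoplus_{i < 2n}\rH^{i}_{c}(X, \ZZ_{\ell}(n))/\text{torsion}$. The weights of $\rH^{i}_{c}$ are at most $i$ \cite{weil2}, so no eigenvalue of $\rho_{\ell}(\phi)$ is a root of unity.

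The point count in the proof of Proposition~\ref{prop:fixed} applies to the elements $g\phi^{r}$ with $r \geq 1$, which are dense in the arithmetic fundamental group; the expression for the numbers $u_{r}$ now comes from the trace formula for $X$ itself. So that Proposition holds for the prime $\ell$. Let $\sigma_{\ell}$ be the pro-$\ell$ part of a positive power of $\phi$ whose image is congruent to $1$ modulo $2\ell$. By the computation following the statement of Proposition~\ref{prop:uniform}, it satisfies the inequality stated there, for some $c$. Together with the property of the eigenvalues of $\rho_{\ell}(\phi)$, these are the only facts used in the proofs of Lemmas \ref{lem:rank} and~\ref{lem:pro-l} for the prime $\ell$.
\end{proof}

\end{document}
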